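\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[all]{xy}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{setup}[thm]{Setup}
\newtheorem{defi}[thm]{Definition}
\newtheorem{rmk}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\cE}{\mathcal E}
\newcommand{\cM}{\mathcal M}
\newcommand{\cO}{\mathcal O}
\newcommand{\Qbar}{\overline{\mathbb Q}}
\newcommand{\ini}{\operatorname{in}}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\GL}{\operatorname{GL}}
\newcommand{\perf}{\mathrm{perf}}

\begin{document}
\title{Symmetric differentials and $\ell$-adic local systems in positive characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{abstract}
Let $X$ be a smooth projective variety over an algebraically closed field of characteristic $p$. We show that if $X$ carries an arithmetic $\ell$-adic local system with infinite monodromy, then $X$ has a nonzero symmetric differential. This is a characteristic $p$ version of a theorem of Brunebarbe, Klingler and Totaro. If the local system is semisimple and large, we show that every smooth projective variety that is generically finite over a subvariety of $X$ has big cotangent bundle. The proof uses crystalline companions and the leading terms of the Taylor series of an $F$-isocrystal.
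\end{abstract}
\maketitle

\section{Introduction}
We first fix the objects that appear in our statements.

\begin{setup}\label{setup}
Let $k$ be an algebraically closed field of characteristic $p>0$, let $W:=W(k)$, and let $\ell\neq p$ be a prime. Let $X$ be a smooth connected projective variety over $k$. A \emph{local system} on $X$ is a lisse $\Qbar_\ell$-sheaf. It is \emph{arithmetic} if it is the pullback, along a morphism of schemes $X\to X_0$, of a lisse sheaf on a smooth variety $X_0$ over a finite field. It is \emph{large} if it has infinite monodromy on the normalization of every curve in $X$. A \emph{symmetric differential} is a global section of $S^n\Omega^1_X$ for some $n\geq1$. We call $\Omega^1_X$ \emph{big} if $S^n\Omega^1_X\otimes H^{-1}$ has a nonzero section for some $n\geq 1$ and some ample line bundle $H$.
\end{setup}

\begin{thm}\label{main}
In Setup \ref{setup}, let $L$ be an arithmetic local system on $X$.
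\begin{enumerate}
\item If $L$ has infinite monodromy, then $X$ has a nonzero symmetric differential.
\item Suppose that $L$ is semisimple and large. Let $Y$ be a smooth connected projective variety of positive dimension, and let $Y\to X$ be generically finite onto its image, possibly inseparably. Then $\Omega^1_Y$ is big.
\end{enumerate}
\end{thm}

Thus, on a smooth projective variety over a finite field with no nonzero symmetric differential, every $\ell$-adic local system has finite geometric monodromy. Over any $k$, the sheaves $R^if_*\Qbar_\ell$ of a smooth proper family over $X$ are arithmetic. There is no hypothesis on $p$, on the rank, or on liftability. Semisimplicity is needed in (2), because abelian varieties over finite fields carry large unipotent local systems.

We deduce Theorem \ref{main} from a statement about isocrystals. An $F$-isocrystal \emph{jumps along} a prime divisor $D$ if its Newton polygons at the generic points of $D$ and of $X$ differ.

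\begin{thm}\label{isoc}
In Setup \ref{setup}, let $\cE$ be a convergent $F$-isocrystal on $X$.
\begin{enumerate}
\item If the Newton polygon of $\cE$ is not constant, then $X$ has a nonzero symmetric differential.
\item If $\cE$ jumps along $D$, then $X$ has a nonzero symmetric differential that vanishes along $D$.
\end{enumerate}
\end{thm}

Esnault asked whether a complex projective manifold with infinite fundamental group has a nonzero symmetric differential. Brunebarbe, Klingler and Totaro \cite{BKT} proved this when the group has a linear representation with infinite image. They also proved the counterpart of Theorem \ref{main}(2) for variations of Hodge structure; see also \cite{Zuo, VZ}. Their arguments use curvature and harmonic maps, and we know of no earlier version of their theorem in characteristic $p$. The closest results there concern constancy on special varieties. Tsuzuki \cite{TsuAb} proved that Newton polygons are constant on abelian varieties over finite fields, which also follows from Theorem \ref{isoc}(2) and purity of the Newton stratification. See also \cite{ES} for simply connected varieties, and the recent preprint \cite{Hyp} for families over bases with $\mu_{\max}(\Omega^1)\leq0$. We do not treat non-arithmetic local systems, and we do not prove that $Y$ in Theorem \ref{main}(2) is of general type.

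\section{Preliminaries}
All $F$-isocrystals are convergent unless stated otherwise. We use three standard facts on a smooth connected variety over a perfect field.
\begin{itemize}
\item[(F1)] The Newton polygon rises under specialization and keeps its endpoints. On each irreducible subvariety, the locus where it differs from the generic polygon is closed \cite[Theorem 2.3.1]{Katz}, \cite[Theorem 3.12]{KedNotes}. In particular, if a direct sum has constant polygon, so does each summand.
\item[(F2)] An $F$-isocrystal with constant polygon has a functorial increasing filtration whose graded pieces are isoclinic of increasing slopes \cite[Corollary 4.2]{KedNotes}.
\item[(F3)] If the ground field contains $\mathbb F_{p^h}$, unit-root $F^h$-isocrystals correspond to $\mathbb Q_{p^h}$-representations of $\pi_1$ \cite[Theorem 2.1]{Crew}. The same holds over the generic point. Hence an isoclinic object of slope $b/h$ has a locally free lattice on which $p^{-b}F^h$ linearizes to an isomorphism.
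\end{itemize}

The passage from local systems to isocrystals rests on the Langlands correspondence of Lafforgue \cite{Laf} and Abe \cite{Abe}, in the following form.

\begin{thm}[{\cite[Theorem 0.1.1]{KedComp}}]\label{companions}
Let $L_0$ be an irreducible lisse $\Qbar_\ell$-sheaf with determinant of finite order on a smooth variety over a finite field. Its Frobenius characteristic polynomials have coefficients in a number field. Their roots have all complex absolute values equal to $1$ and are units away from $p$. For every $\iota\colon\Qbar\to\Qbar_p$ there is an irreducible overconvergent $F$-isocrystal with $\Qbar_p$-coefficients, the $\iota$-companion, whose Frobenius characteristic polynomials are the images under $\iota$ of those of $L_0$.
\end{thm}

The end of the next proof is an argument of Koshikawa \cite{Kos}; see also \cite{TsuAb}.

\begin{lem}\label{transfer}
Let $L$ be an arithmetic local system on $X$, with semisimplification $L^{ss}$. There is an $F$-isocrystal $\cE$ on $X$ with the following property. If $f\colon Y\to X$ is a morphism from a smooth connected projective $k$-variety and $f^*L^{ss}$ has infinite monodromy, then the Newton polygon of $f^*\cE$ is not constant.
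\end{lem}

\begin{proof}
Write $L=g^*L_0$ with $g\colon X\to X_0$. Replace $L_0$ by the sum of its irreducible constituents, each twisted by a character of the finite base field so that its determinant has finite order \cite[1.3.4]{Del}. This does not change $L^{ss}$. As $\iota$ varies, these constituents have finitely many $\iota$-companions. Let $\cE_0$ be the sum of their underlying convergent $F$-isocrystals and set $\cE:=g^*\cE_0$.

Suppose that $f^*\cE$ has constant polygon. It suffices to show that $f^*g^*L_0$ has finite monodromy. Spread $Y\to X_0$ out to $\mathcal Y\to X_0$, where $\mathcal Y\to S$ is smooth and projective with geometrically connected fibres, $S$ is a smooth connected $\mathbb F_p$-variety, and $\Spec k\to S$ is dominant. By (F1) and properness, we may shrink $S$ so that $\cE_0$ has constant polygon on $\mathcal Y$. By the homotopy exact sequence, the fundamental groups of all geometric fibres have the same image in $\pi_1(\mathcal Y)$. So we must show that $L_0$ has finite geometric monodromy on a closed fibre $Y_0$.

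The sheaf $L_0|_{Y_0}$ is pure, hence geometrically semisimple \cite[3.4.1]{Del}, and we may treat its irreducible constituents separately. Each is a twist, by a constant algebraic character, of a sheaf $L'$ with determinant of finite order. Fix $\iota$. The $\iota$-companions of the various $L'$ satisfy (F1). After shifting, their slopes together give those of the $\iota$-companion of $L_0$ on $Y_0$, which are constant. Hence the $\iota$-companion of each $L'$ has constant polygon. It is irreducible and $Y_0$ is proper, so it is isoclinic by (F2). Its slope is $0$ because its determinant has finite order.

This holds for all $\iota$, so the Frobenius eigenvalues of $L'$ are units at every finite place. By Kronecker's theorem they are roots of unity. Their degrees are bounded, so their orders divide a fixed integer. By Chebotarev's theorem the algebraic monodromy group of $L'$ contains no nontrivial torus. It is reductive, hence finite.
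\end{proof}

We now study the Taylor series of an $F$-isocrystal $\cE\neq0$ at the generic point of $X$. A \emph{chart} is a nonempty affine open $\Spec A\subset X$ with \'etale coordinates $t_1,\dots,t_d$, together with a smooth $p$-adically complete lift $\tilde A$ over $W$, lifts of the $t_i$, and the Frobenius lift $t_i\mapsto t_i^p$. On a chart, $\cE$ is a finite projective $\tilde A[1/p]$-module $M_A$ with a connection $\nabla$ and a horizontal Frobenius $F$.

\begin{setup}\label{local}
Fix a chart. Let $K:=k(X)$. Let $\cO$ be the $p$-adic completion of $\tilde A_{(p)}$, a Cohen ring of $K$ with valuation $v$, and set $M:=M_A\otimes_{\tilde A}\cO$. Choose $h\geq1$ such that the generic slopes lie in $\frac1h\mathbb Z$. Let $q:=p^h$ and let $\sigma$ be the $h$-th power of the Frobenius lift. Let $\varphi:=p^{-b}F^h$, where $b/h$ is the least generic slope. The distinct slopes of $\varphi$ on $M$ are integers $0=a_1<a_2<\cdots$; call the largest one $a$.

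Choose lattice bases of the graded pieces of the slope filtration as in (F3). Lift them to $M$, and multiply the lifts from the $i$-th piece by $p^{Ni}$ with $N\gg0$. We obtain a basis $(e_j)$ of $M$ in which the matrix $\Phi$ of $\varphi$ satisfies
\begin{equation}\label{nearly}
\Phi\equiv\Delta\pmod{p^{3a+1}},\qquad \Delta=\operatorname{diag}(p^{a_i}U_i),\qquad U_i\text{ invertible over }\cO .
\end{equation}
It follows that $\Phi^{-1}\equiv\Delta^{-1}\pmod{p^{a+1}}$, and that $\Phi$ and $p^a\Phi^{-1}$ are integral. Let $\Lambda$ be the $\cO$-span of the $e_j$, and let $\bar U:=\operatorname{diag}(U_i)\bmod p$.
\end{setup}

Let $u=(u_1,\dots,u_d)$ be variables. For $c\in\cO[1/p]$ and $m\in M$, set
\[
\tau(c):=\sum_J\frac{\partial^Jc}{J!}u^J,\qquad T(m):=\sum_J\frac{\nabla^Jm}{J!}u^J .
\]
Then $\tau(\cO)\subset\cO[[u]]$ and $T(cm)=\tau(c)T(m)$. Extend $\sigma$ to power series by $\sigma(u_i):=(t_i+u_i)^q-t_i^q$. Horizontality of $\varphi$ means that $T\circ\varphi=(\varphi\otimes\sigma)\circ T$. So the \emph{Taylor matrix} $\Theta$, defined by $T(e_j)=\sum_i\Theta_{ij}e_i$, satisfies
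\begin{equation}\label{funct}
\Theta\,\tau(\Phi)=\Phi\,\sigma(\Theta),\qquad \Theta|_{u=0}=1 .
\end{equation}
Its entries converge on the open unit polydisc, because $\cE$ is convergent.

\begin{defi}
Fix an irrational number $r_0\in(0,1)$ and set $r_n:=r_0q^{-n}$. Fix a $\sigma$-equivariant embedding $\cO\subset W(\bar K)$. Let $\Xi=\sum_J\Xi_Ju^J$ be a nonzero matrix of series over $W(\bar K)[1/p]$ that converge on the open unit polydisc. Set
\[
w_n(\Xi):=\min_J\big(v(\Xi_J)+r_n|J|\big),
\]
where $v$ of a matrix is the least valuation of an entry. As $r_n$ is irrational, all $J$ attaining the minimum have the same degree $|J|=e$ and the same valuation $v(\Xi_J)=c$. The \emph{initial form} is
\[
\ini_n(\Xi):=p^{-c}\sum_{|J|=e}\Xi_Ju^J \bmod p .
\]
It is a nonzero matrix of homogeneous polynomials of degree $e$.
\end{defi}

Multiplication by an invertible matrix $G$ over $\cO[[u]]$ preserves $w_n$, and multiplies $\ini_n$ by $G|_{u=0}\bmod p$. Moreover $\sigma(u_i)-u_i^q\in pu_i\cO[u]$ and $r_0<1$, so
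\begin{equation}\label{scale}
w_{n+1}(\sigma\Xi)=w_n(\Xi),\qquad \ini_{n+1}(\sigma\Xi)=\ini_n(\Xi)^{(q)} .
\end{equation}
Here $(\cdot)^{(q)}$ raises every entry to the $q$-th power. Identifying $u_i$ with $dt_i$, we regard $\ini_n(\Theta)$ as a matrix with entries in $S^e\Omega^1_{K/k}$.

\begin{rmk}\label{change}
Let $\Spec A'$ be a second chart, with coordinates $t'_i$. By formal smoothness, the inclusion $A'\subset K$ lifts to a $W$-algebra map $\tilde A'\to\cO$, and $\tilde A'[1/p]\cap\cO=\tilde A'$. The crystal property gives a horizontal identification $M=M_{A'}\otimes\cO$. The Taylor series in the two charts differ by the substitution $u'_i=\tau(t'_i)-t'_i$. This is an automorphism of $\cO[[u]]$ preserving the ideal $(u)$, and its linear part sends $u'_i$ to $dt'_i$. Hence $w_n(\Theta)$ and $\ini_n(\Theta)$ may be computed in either chart. A change of basis $G$ of $\Lambda$ replaces $\Theta$ by $G^{-1}\Theta\tau(G)$. It preserves $w_n(\Theta)$ and conjugates every $\ini_n(\Theta)$ by $G\bmod p$.
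\end{rmk}

The link between the growth of $\Theta$ and the slopes goes back to Dwork \cite{Dwo}. Lemmas \ref{bounded} and \ref{corner} below are close to results of Chiarellotto and Tsuzuki \cite{CT} in one variable. The extra information that we need is the recursion for initial forms in the next lemma.

\begin{lem}\label{periodic}
In Setup \ref{local}, let $\Xi$ be either the matrix $\Theta$ or a nonzero convergent row vector with $\Xi\,\tau(\Phi)=\sigma(\Xi)$. There is an integer $\gamma(\Xi)\in[0,a]$ such that $w_{n+1}(\Xi)=w_n(\Xi)-\gamma(\Xi)$ for all $n\gg0$. Moreover,
\begin{equation}\label{recursion}
\ini_{n+1}(\Theta)=\bar U\,\ini_n(\Theta)^{(q)}\,\bar U^{-1}\qquad\text{for all }n\gg0 .
\end{equation}
\end{lem}

\begin{proof}
Cut $\Xi$ into blocks $\Xi_{ij}$ according to the slopes, and set $\delta_{ij}:=a_j-a_i\in[-a,a]$. In the case of a row vector there is a single block row, for which we use $a_i=0$ and $U_i=1$ on the left. Let $m_n:=w_n(\Xi)$. The functional equation, \eqref{nearly} and \eqref{scale} give
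\[
\Xi_{ij}=p^{-\delta_{ij}}\,U_i\,\sigma(\Xi_{ij})\,\tau(U_j)^{-1}+E_{ij},\qquad w_{n+1}(E_{ij})\geq m_n+a+1 .
\]
The first term on the right has $w_{n+1}$ equal to $w_n(\Xi_{ij})-\delta_{ij}$. The minimum of these numbers is at most $m_n+a$. So the $E_{ij}$ affect neither $m_{n+1}$ nor $\ini_{n+1}(\Xi)$, and
\[
m_{n+1}=\min_{i,j}\big(w_n(\Xi_{ij})-\delta_{ij}\big).
\]
Call a block \emph{dominant at $n$} if $w_n(\Xi_{ij})=m_n$. The blocks dominant at $n+1$ are those attaining the displayed minimum. Let $\gamma_n$ be the largest $\delta_{ij}$ among the blocks dominant at $n$. Then $m_{n+1}\leq m_n-\gamma_n$, so a block dominant at $n+1$ satisfies
\[
\gamma_{n+1}\geq\delta_{ij}=w_n(\Xi_{ij})-m_{n+1}\geq m_n-m_{n+1}\geq\gamma_n .
\]
Thus $\gamma_n$ is nondecreasing and is eventually equal to some $\gamma$. From then on all these inequalities are equalities. So $m_{n+1}=m_n-\gamma$, and every block dominant at $n+1$ has $\delta_{ij}=\gamma$ and is dominant at $n$. The set of dominant blocks therefore stabilizes, and \eqref{recursion} follows from \eqref{scale}. Finally $\gamma\geq0$, because $m_{n+1}\leq m_n$.
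\end{proof}

\begin{lem}\label{bounded}
If $\gamma(\Theta)=0$, then the Newton polygon of $\cE$ is constant on $X$.
\end{lem}

\begin{proof}
The numbers $w_n(\Theta)$ are bounded below and $r_n\to0$, so the coefficients of $\Theta$ are bounded. By Remark \ref{change} this holds in every chart. We may therefore assume that our chart contains a given closed point $x$.

The module $M_A$ is a direct summand of a free module and $\tilde A[1/p]\cap\cO=\tilde A$. Hence $T$ maps $M_A$ into $M_A\otimes_{\tilde A}\tilde A[[u]]$. Specialize along the Teichm\"uller lift $\tilde A\to W$ of $x$, and let $\tau_x\colon\tilde A\to W[[u]]$ be the specialization of $\tau$. We obtain a Frobenius-equivariant map of finite projective $W[[u]][1/p]$-modules
\[
M_A\otimes_{\tilde A,\tau_x}W[[u]]\longrightarrow \cE_x\otimes_WW[[u]] .
\]
It is the identity modulo $u$, so its determinant is nonzero. Let $\kappa$ be an algebraic closure of the fraction field of $k[[u]]$. The Frobenius-equivariant map $W[[u]]\to W(\kappa)$ is injective, so our map becomes an isomorphism over $W(\kappa)[1/p]$. The source then has the generic polygon of $\cE$, and the target has the polygon at $x$.
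\end{proof}

\begin{lem}\label{basis}
Let $D\subset X$ be a prime divisor with local ring $R\subset K$. There is a basis of $\Lambda$ in which $\ini_n(\Theta)$ has entries in the symmetric algebra of $\Omega^1_{R/k}$ for every $n$. If $D$ meets the chart of Setup \ref{local}, we may also arrange that $\Phi$ and $p^a\Phi^{-1}$, taken in this basis, reduce modulo $p$ to matrices over $R$.
\end{lem}

\begin{proof}
Choose a chart $\Spec A'$ that meets $D$, taking the chart of Setup \ref{local} if possible. Let $\tilde R\subset\cO$ be the localization of $\tilde A'$ at the prime ideal of $D$. Then $\tilde R/p=R$ and $\tilde R[1/p]\cap\cO=\tilde R$. Set $M_R:=M_{A'}\otimes\tilde R$ and $N:=M_R\cap\Lambda$.

The $\tilde R$-module $N$ is finitely generated, since $M_R$ is a summand of a free module and $\Lambda$ is bounded. As $N/pN$ embeds into $\Lambda/p\Lambda$, it is free over the discrete valuation ring $R$. Lifts of a basis generate $N$ by Nakayama's lemma, and they are linearly independent modulo $p\Lambda$. They therefore form a basis both of $\Lambda$ and of $M_R$.

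The connection preserves $M_R$. So in this basis, and in the coordinates of $A'$, the coefficients of $\Theta$ lie in $\tilde R[1/p]$. The scaled coefficients that define $\ini_n(\Theta)$ then lie in $\tilde R[1/p]\cap\cO=\tilde R$. If $A'=A$, then $\Phi$ and $p^a\Phi^{-1}$ have entries in $\tilde R[1/p]\cap\cO$ as well.
\end{proof}

The next three lemmas are needed only for the second parts of Theorems \ref{main} and \ref{isoc}. The first uses the minimal slope theorem of Tsuzuki \cite{TsuMin} and D'Addezio \cite[Theorem 1.2.2]{DA}. It implies that if an irreducible overconvergent $F$-isocrystal on a smooth variety has constant polygon, then every nonzero convergent sub-$F$-isocrystal has the same least slope as the whole.

\begin{lem}\label{corner}
If $\cE$ is irreducible, then $\gamma(\Theta)=a$.
\end{lem}

\begin{proof}
Since $0$ is a slope of $\varphi$, the Dieudonn\'e--Manin theorem gives a nonzero $\cO$-linear map $\beta\colon M\to W(\bar K)[1/p]$ with $\beta\varphi=\sigma\beta$. The row vector $\Xi:=(\beta T(e_j))_j$ satisfies $\Xi\tau(\Phi)=\sigma(\Xi)$. Let $\gamma:=\gamma(\Xi)$. As $w_n(\Xi)-w_n(\Theta)$ is bounded below, we have $\gamma\leq\gamma(\Theta)\leq a$. We will prove that $\gamma=a$.

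We first construct an isoclinic quotient of $M$ of slope $\gamma$. For $m\in M$, set
\[
\nu(m):=\liminf_{n\to\infty}\big(w_n(\beta T(m))+n\gamma\big).
\]
The function $\nu$ is ultrametric and satisfies
\[
\nu(cm)=v(c)+\nu(m),\qquad \nu(\varphi m)=\nu(m)+\gamma,\qquad \nu(\nabla^Jm/J!)\geq\nu(m).
\]
The second relation follows from \eqref{scale}. The third holds because $T(\nabla^Jm/J!)=\partial_u^JT(m)/J!$, and $\partial_u^J/J!$ lowers $w_n$ by at most $r_n|J|$. By Lemma \ref{periodic}, $\nu$ never equals $-\infty$, and $\nu(e_j)<\infty$ for some $j$. Hence $Q:=M/\{\nu=\infty\}$ is a nonzero module with Frobenius and connection, and $\nu$ defines a norm on it. The lattice $Q^\circ:=\{\nu\geq0\}$ is stable under all $\nabla^J/J!$ and under $\varphi':=p^{-\gamma}\varphi$. The map $\varphi'$ is injective on $Q^\circ/p$.

We claim that $\varphi'$ takes $K$-linearly independent elements $m_i$ of $Q^\circ/p$ to independent elements. If not, choose a shortest relation $\sum c_i\varphi'(m_i)=0$, with $c_1=1$. Apply $T$ and reduce modulo $(p,u_1^q,\dots,u_d^q)$. Since $T\varphi'=(\varphi'\otimes\sigma)T$ and $T$ is integral on $Q^\circ$, we have $T(\varphi'm_i)\equiv\varphi'(m_i)$. Thus $\sum\tau(c_i)\varphi'(m_i)\equiv0$, and minimality gives $\tau(c_i)\equiv c_i$ for all $i$. The $t_j$ form a $p$-basis of $K$, so $c_i\in K^q$. Then $\varphi'$ kills $\sum c_i^{1/q}m_i\neq 0$, a contradiction. The claim shows that $Q$ is isoclinic of slope $\gamma$.

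Next we spread $Q$ out. Shrink $\Spec A$ so that the polygon of $\cE$ is constant on it. Then $Q$ is a quotient of the generic fibre of one graded piece of the slope filtration. The Galois group of $K$ surjects onto $\pi_1(\Spec A)$, so by (F3) we have $Q=Q_A\otimes\cO$ for an isoclinic $F^h$-isocrystal $Q_A$ on $\Spec A$. The projection $M\to Q$ is a $\varphi$-invariant element of $P\otimes_{\tilde A}\cO$, where $P:=\operatorname{Hom}(M_A,Q_A)$. To see that it lies in $P$, it suffices to show that $\varphi-1$ is injective on $P\otimes_{\tilde A}(\cO/\tilde A)$.

By (F2) and (F3), we may assume for this that $P=P^\circ[1/p]$ and $\varphi=p^j\varphi_0$, where $P^\circ$ is finite projective over $\tilde A$ and $\varphi_0$ linearizes to an isomorphism on $P^\circ$. The module $\cO/\tilde A$ is $p$-torsion free and $p$-adically separated, with reduction $K/A$. So a nonzero invariant element $y$ can be scaled to be integral with nonzero reduction $\bar y\in P^\circ\otimes(K/A)$. Then $\bar y$ has a pole of some order $e>0$ along some prime divisor, and $\varphi_0(\bar y)$ has a pole of order $qe$ there. This forces first $j=0$ and then $qe=e$, which is absurd.

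Dualizing, we obtain a nonzero isoclinic sub-$F^h$-isocrystal of $\cE^\vee|_{\Spec A}$ whose slope corresponds to $-\gamma$. The sum of its translates under $F$ is a sub-$F$-isocrystal of the same slope. The overconvergent $F$-isocrystal $\cE^\vee|_{\Spec A}$ is irreducible, because its overconvergent subobjects extend to $X$ \cite[Proposition 5.3.1]{KedSS}. Its least slope corresponds to $-a$. The minimal slope theorem gives $\gamma=a$.
\end{proof}

We turn to the positivity of the jumping locus. Let $V$ be a $k$-variety with a morphism to $X$. On each small affine open $\Spec B$ of the perfection $V^{\perf}$, the isocrystal $\cE$ gives a finite projective $W(B)[1/p]$-module with a bijective semilinear map $F$. A \emph{lattice on $V$} is a subsheaf $\cM$ of finite projective $W(B)$-modules that spans these modules. Inclusions of lattices can be tested at the generic point, since $W(B)[1/p]\cap W(\operatorname{Frac}B)=W(B)$. We use two results of Bhatt and Scholze \cite[Theorems 1.1 and 5.7]{BS}.
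\begin{itemize}
\item[(W1)] The lattices in $W(B)[1/p]^n$ that lie between $p^cW(B)^n$ and $p^{-c}W(B)^n$ are parametrized by the perfection of a projective $\mathbb F_p$-scheme.
\item[(W2)] An inclusion of lattices $\cM'\subset\cM$ has a determinant $\det(\cM/\cM')\in\operatorname{Pic}(V^{\perf})=\operatorname{Pic}(V)[1/p]$. It is compatible with pullback and additive in chains. It is the usual determinant when $\cM/\cM'$ is a vector bundle on $V^{\perf}$.
\end{itemize}
If $F\cM\subset\cM$, set $\lambda(\cM):=\det(\cM/F\cM)$. The module $F^j\cM/F^{j+1}\cM$ is the $j$-th Frobenius pullback of $\cM/F\cM$. Hence
\begin{equation}\label{telescope}
\det(\cM/F^n\cM)=\frac{p^n-1}{p-1}\,\lambda(\cM).
\end{equation}

\begin{lem}\label{nef}
Let $V$ be a normal projective variety with a morphism to $X$, and let $\cM$ be a lattice on $V$ with $F\cM\subset\cM$.
\begin{enumerate}
\item The class $\lambda(\cM)$ is nef.
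\item Let $\alpha$ be the least slope at the generic point of $V$, and let $D\subset V$ be a prime divisor on which all slopes exceed $\alpha$. There is $\epsilon>0$ such that $\lambda(\cM)\cdot C\geq\epsilon\,D\cdot C$ for every smooth projective curve $C$ that lies in the smooth locus of $V$ and contains a point with least slope $\alpha$.
\end{enumerate}
\end{lem}

\begin{proof}
Pull $\cM$ back to a smooth projective curve $C$. Write $\bar\cM:=\cM/p\cM$, and write $\deg(\cM/\cM')$ for the degree of the determinant. Let $c_0$ be an upper bound for the degrees of the locally free subsheaves of $\bar\cM$, including $0$.

Let $p^e\cM\subset\cM'\subset\cM$ be a lattice, with $e\geq1$. The image $I$ of $\cM'\to\bar\cM$ is finitely generated and torsion free on $C^{\perf}$, hence a vector bundle. So the kernel of this map is a lattice $p\cM''$, with $p^{e-1}\cM\subset\cM''\subset\cM$. By (W2),
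\[
\deg(\cM/\cM')=\deg\bar\cM-\deg I+\deg(\cM/\cM'').
\]
We have $\deg I\leq c_0$. If $I\neq0$ and the map $\cM'\to\bar\cM$ vanishes on an effective $\mathbb Z[1/p]$-divisor $G$, then $I(G)\subset\bar\cM$, and so $\deg I\leq c_0-\deg G$.

Iterate this formula, starting from $\cM'=F^n\cM$, for which $e=O(n)$. Let $k_n$ be the largest integer with $F^n\cM\subset p^{k_n}\cM$ on $C$. After $k_n$ steps we reach the lattice $p^{-k_n}F^n\cM$. Thus, if $p^{-k_n}F^n\bmod p$ vanishes on an effective divisor $G_n$, then \eqref{telescope} gives
\begin{equation}\label{degree}
\frac{p^n-1}{p-1}\,\lambda(\cM)\cdot C\geq\deg G_n-O(n).
\end{equation}
Taking $G_n=0$ and $n\to\infty$ proves (1).

For (2), the Dieudonn\'e--Manin theorem at the generic point of $V$ gives an integer $c$ with $F^n\cM\subset p^{\lceil n\alpha\rceil-c}\cM$ on $V$ for all $n$. Applied to $D$, it gives integers $n_0$ and $b\geq n_0\alpha+c+1$ with $F^{n_0}\cM\subset p^b\cM$ on $D$. Cover the smooth locus of $V$ by finitely many affine opens on which $\cM$ is free and $D$ has an equation $z$. Let $\Phi_n$ be the matrix of $F^n$ on such an open. The first $b$ Teichm\"uller digits of $\Phi_{n_0}$ vanish on $D$. Hence $\Phi_{n_0}$ is divisible by $[z^\delta]$ modulo $p^b$, for some positive $\delta\in\mathbb Z[1/p]$ independent of the open.

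Now $\Phi_n$ is the product of $\Phi_{n-n_0}$ and the $(n-n_0)$-th Frobenius twist of $\Phi_{n_0}$. Therefore $\Phi_n$ is divisible by $[z^{\delta p^{n-n_0}}]$ modulo $p^{b_n}$, where
\[
b_n=b+\lceil(n-n_0)\alpha\rceil-c\geq n\alpha+1 .
\]
For a curve $C$ as in (2) we have $k_n\leq n\alpha$, so $b_n\geq k_n+1$. Also $C\not\subset D$, so $[z]$ is a nonzerodivisor on $C$ modulo every power of $p$. It follows that $p^{-k_n}F^n\bmod p$ vanishes on $G_n=\delta p^{n-n_0}D|_C$. By \eqref{degree} we may take $\epsilon=(p-1)\delta p^{-n_0}$.
\end{proof}

The induction in the next proof is modelled on the familiar use of Hasse invariants on the strata of moduli spaces of abelian varieties.

\begin{lem}\label{big}
Suppose that the Newton polygon of $\cE$ is nonconstant on every curve in $X$. Let $f\colon Y\to X$ be as in Theorem \ref{main}(2), and let $Z\subset Y$ be the sum of the prime divisors along which $f^*\cE$ jumps. Then $Z$ is big.
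\end{lem}

\begin{proof}
Let $V$ be a normal projective variety of dimension $e$ with a morphism to $X$ that is generically finite onto its image $\bar V$. Let $\cM$ be a lattice on $V$ with $F\cM\subset\cM$. The class
\[
\mu:=\sum_{m\geq1}\lambda\big(\textstyle\bigwedge^m\cM\big)
\]
is nef by Lemma \ref{nef}(1). We claim that $\mu^e>0$, and argue by induction on $e$. The case $e=0$ is trivial.

Let $e\geq1$. The closed locus in $\bar V$ where the polygon differs from the generic one meets every curve in $\bar V$. It therefore has a component of codimension one. Let $D\subset V$ be a prime divisor that dominates this component. For some $m$, the least slope of $\bigwedge^m\cE$ on $D$ exceeds its generic least slope on $V$. Let $H$ be ample and let $t>0$ be rational. A positive multiple of $(\mu+tH)^{e-1}$ is the class of a general complete intersection curve, to which Lemma \ref{nef}(2) applies. Hence
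\[
\mu\cdot(\mu+tH)^{e-1}\geq\epsilon\,D\cdot(\mu+tH)^{e-1},
\]
with $\epsilon>0$ independent of $t$. Letting $t\to0$ gives $\mu^e\geq\epsilon\,\mu^{e-1}\cdot D$. The right side is positive by induction, applied to the normalization of $D$. This proves the claim, so $\mu$ is big.

We now choose a particular lattice. Let $Y^\circ\subset Y$ be the open set where $f^*\cE$ has its generic polygon. Over $(Y^\circ)^{\perf}$ the slope filtration splits uniquely, because $F-1$ is bijective on isoclinic objects of nonzero slope over a perfect ring. By (F3), for a suitable $h$ there is a lattice $\cM^\circ=\bigoplus\cM_i$ on $Y^\circ$ with $F^h\cM_i=p^{b_i}\cM_i$. Multiplying $F$ by a power of $p$ only shifts the slopes, so we may assume that $F\cM^\circ\subset\cM^\circ$.

The lattice $\cM^\circ$ extends to a modification of $Y$. Indeed, cover $Y^{\perf}$ by finitely many affine opens, and on each write the module defined by $\cE$ as a summand of a free module. Add to the generic fibre of $\cM^\circ$ a generic lattice in the complementary summand. By (W1), this defines a rational map to a projective scheme, up to a Frobenius twist. Let $\pi\colon V\to Y$ be a birational morphism from a normal projective variety that resolves all these maps. The resulting local lattices are stable under the projectors onto the summands, and their relevant summands agree on overlaps, since both facts can be tested at the generic point. We obtain a lattice $\cM$ on $V$ with $F\cM\subset\cM$ that agrees with $\cM^\circ$ over $Y^\circ$.

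Over $Y^\circ$, each $\bigwedge^m\cM$ is a direct sum of pieces $\cM'$ with $F^h\cM'=p^{b'}\cM'$. The determinant of $\cM'/p\cM'$ is isomorphic to its own $p^h$-th power, so it is torsion. By (W2) and \eqref{telescope}, $\mu$ is torsion on $\pi^{-1}(Y^\circ)$. A positive multiple of $\mu$ is therefore represented by a big divisor supported outside $\pi^{-1}(Y^\circ)$. Its pushforward to $Y$ is a big divisor supported on $Z$. Hence $Z$ is big.
\end{proof}

\section{The Proof}
The following diagram records the steps of the argument. In short, the initial forms of the Taylor matrix are repeated $q$-th powers of fixed forms. Their poles are bounded, so those forms have no poles.
\[
\xymatrix@C=1.7cm@R=1cm{
L\ar[r]^-{\text{Lemma \ref{transfer}}}
&\cE\ar[r]^-{\text{Lemma \ref{bounded}}}\ar[d]_-{\text{Lemma \ref{nef}}}
&\Theta\ar[r]^-{\text{Lemma \ref{periodic}}}
&\eta\ar[r]^-{\text{Lemma \ref{norm}}}
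&s\ar[d]^-{\text{Lemma \ref{corner}}}\\
&\mu\ar[r]^-{\text{Lemma \ref{big}}}
&Z\ar[rr]
&&\Omega^1_Y\text{ big}
}
\]
The entries have the following meanings.
\begin{itemize}
\item $\cE$ is the sum of the crystalline companions of $L$. Its Newton polygon is not constant.
\item $\Theta$ is the Taylor matrix of $\cE$ at the generic point. Its coefficients are unbounded.
\item $\eta$ is an entry of an initial form of $\Theta$, taken in a Frobenius-invariant basis over a finite separable extension of $K$. For a generically ordinary family of elliptic curves, it is a power of the logarithmic derivative of the Serre--Tate parameter.
\item $s$ is the product of the Galois conjugates of $\eta$. It is a symmetric differential.
\item $\mu$ is the determinant class of a lattice, and $Z$ is the divisor along which $\cE$ jumps. Both are big when $L$ is semisimple and large.
\end{itemize}
It remains to construct $s$.

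\begin{lem}\label{norm}
In Setup \ref{local}, suppose that $\gamma(\Theta)>0$. Then $X$ has a nonzero symmetric differential $s$ with the following property. If $\gamma(\Theta)=a$, then $s$ vanishes along every prime divisor $D$ that meets the chart and on which all slopes of $\varphi$ are positive.
\end{lem}

\begin{proof}
Choose $n$ so large that $w_n(\Theta)<0$ and that both formulas of Lemma \ref{periodic} hold from $n$ onwards. The constant term of $\Theta$ is the identity, so $\ini_n(\Theta)$ has degree $e>0$. By Lang's theorem there are a finite Galois extension $K'/K$ and an invertible matrix $g$ over $K'$ with $\bar Ug^{(q)}=g$. Set $\Gamma:=g^{-1}\ini_n(\Theta)g$. Then \eqref{recursion} becomes
\begin{equation}\label{powers}
g^{-1}\,\ini_{n+j}(\Theta)\,g=\Gamma^{(q^j)}\qquad\text{for all }j\geq0 .
\end{equation}
Let $\eta\in S^e\Omega^1_{K/k}\otimes_KK'$ be a nonzero entry of $\Gamma$. Let $s$ be the product of the $\theta(\eta)$ over all $\theta\in\operatorname{Gal}(K'/K)$. It is a rational section of $S^{e[K':K]}\Omega^1_X$, and it is nonzero because the symmetric algebra is a domain.

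Let $D$ be a prime divisor with local ring $R$. Let $\ord$ be any extension to $K'$ of the normalized valuation of $R$. Extend it to symmetric forms by taking the least order of the coefficients with respect to a basis of $\Omega^1_{R/k}$. This is a Gauss valuation, so it is additive on products. Let $\psi_j$ be the matrix $\ini_{n+j}(\Theta)$ in the basis of Lemma \ref{basis}; thus $\ord(\psi_j)\geq0$. By \eqref{powers} and Remark \ref{change}, $\Gamma^{(q^j)}$ is the conjugate of $\psi_j$ by a matrix over $K'$ that does not depend on $j$. Hence there is a constant $c$ with
\begin{equation}\label{estimate}
q^j\ord(\eta)\geq\ord(\psi_j)-c\qquad\text{for all }j\geq0 .
\end{equation}
Letting $j\to\infty$ gives $\ord(\eta)\geq0$. This holds at every place of $K'$ above every $D$, so $s$ is regular in codimension one. As $X$ is smooth, $s$ is a global section.

Now suppose that $\gamma(\Theta)=a$ and that $D$ is as in the statement. Work in the basis of Lemma \ref{basis}. Let $\bar\Phi$ and $\bar\Psi$ be the reductions of $\Phi$ and $p^a\Phi^{-1}$; they are matrices over $R$. Equation \eqref{funct} holds in every basis, and reads
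\[
p^a\Theta=\Phi\,\sigma(\Theta)\,\tau(p^a\Phi^{-1}).
\]
The outer factors on the right are integral, and $w_{n+j+1}(p^a\Theta)=w_{n+j}(\Theta)=w_{n+j+1}(\sigma\Theta)$. Taking initial forms gives $\psi_{j+1}=\bar\Phi\,\psi_j^{(q)}\,\bar\Psi$. Therefore
\[
\psi_j=\bar\Phi\,\bar\Phi^{(q)}\cdots\bar\Phi^{(q^{j-1})}\;\psi_0^{(q^j)}\;\bar\Psi^{(q^{j-1})}\cdots\bar\Psi .
\]
All slopes of $\varphi$ at the generic point of $D$ are positive, so $\varphi$ is nilpotent there modulo $p$. That is, for some $j_0$ the product $\bar\Phi\,\bar\Phi^{(q)}\cdots\bar\Phi^{(q^{j_0-1})}$ vanishes modulo the maximal ideal of $R$. For $j\geq j_0$, the $q^{j-j_0}$-th Frobenius twist of this product is a factor in the formula for $\psi_j$. Hence $\ord(\psi_j)\geq q^{j-j_0}$. By \eqref{estimate}, $\ord(\eta)\geq q^{-j_0}>0$ at every place above $D$, and so $s$ vanishes along $D$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{isoc}]
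For (1), Lemma \ref{bounded} shows that $\gamma(\Theta)>0$, and Lemma \ref{norm} applies.

For (2), (F1) gives an $m$ such that the least slope of $\bigwedge^m\cE$ on $D$ exceeds its least generic slope. Replace $\cE$ by an irreducible constituent of $\bigwedge^m\cE$ in which the least generic slope occurs. All slopes of this constituent on $D$ still exceed its least generic slope. Choose the chart in Setup \ref{local} so that it meets $D$. Then $\gamma(\Theta)>0$ by Lemma \ref{bounded}, and $\gamma(\Theta)=a$ by Lemma \ref{corner}. Lemma \ref{norm} gives a nonzero symmetric differential that vanishes along $D$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Let $\cE$ be the $F$-isocrystal of Lemma \ref{transfer}.

We first prove (1). If $L^{ss}$ has infinite monodromy, then the polygon of $\cE$ is not constant, and Theorem \ref{isoc}(1) applies. Otherwise, let $X'\to X$ be a connected finite \'etale Galois cover that trivializes $L^{ss}$. The pullback of $L$ to $X'$ is unipotent and nontrivial, so $H^1(X',\mathbb Q_\ell)\neq0$. Hence the Albanese variety of $X'$ is nonzero. Pullback of $1$-forms from the Albanese variety is injective \cite{Igu}, so $X'$ has a nonzero $1$-form. The product of its Galois conjugates descends to a nonzero symmetric differential on $X$.

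Finally we prove (2). By Lemma \ref{transfer}, the polygon of $\cE$ is nonconstant on every curve in $X$. By Lemma \ref{big}, the divisor $Z\subset Y$ along which the pullback of $\cE$ jumps is big. Apply Theorem \ref{isoc}(2) on $Y$ to each component of $Z$ and multiply the resulting sections. This gives a nonzero section $s$ of $S^n\Omega^1_Y\otimes\cO_Y(-Z)$ for some $n\geq1$. Choose $m\geq1$ and an ample line bundle $H$ such that $\cO_Y(mZ)\otimes H^{-1}$ has a nonzero section. Its product with $s^m$ is a nonzero section of $S^{mn}\Omega^1_Y\otimes H^{-1}$. Thus $\Omega^1_Y$ is big.
\end{proof}

\end{document}
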